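\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\d}{\partial}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\title{Spectral Determination of the Ellipse among Strictly Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an ellipse of any eccentricity is determined among all smooth, strictly convex planar domains by its Dirichlet or Neumann spectrum, or by its Robin spectrum with constant Robin function. No symmetry, closeness or genericity is assumed. For variable Robin functions, we upgrade infinitesimal rigidity of the ellipse in the symmetric class to local uniqueness. There are two main ingredients. The first is a sharp inequality: among strictly convex domains with the area, perimeter and first three Marvizi--Melrose invariants of a given ellipse, that ellipse is the only maximizer of $\int\kappa^2\,ds$. The second is that the Marvizi--Melrose invariants can be recovered from the spectrum without the noncoincidence condition.
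\end{abstract}

\maketitle

\section{Introduction}

In this paper, we show that every ellipse can be heard among strictly convex domains. By a domain we mean a bounded, connected open set $\Omega\subset\R^2$ with $C^\infty$ boundary. It is strictly convex if the curvature $\kappa$ of $\d\Omega$ is positive. We study the eigenvalue problem
\begin{equation}\label{PDE}
\begin{cases}
-\Delta u=\lambda^2u & \text{in }\Omega,\\
\d_\nu u=Ku & \text{on }\d\Omega,
\end{cases}
\end{equation}
where $\nu$ is the outward normal and $K\in C^\infty(\d\Omega;\R)$ is the Robin function, together with its Dirichlet counterpart. The Neumann problem is the case $K=0$. Eigenvalues are counted with multiplicity. Our main result is the following.

\begin{theo}\label{main}
Let $E$ be any ellipse and $\Omega$ any strictly convex domain.
\begin{enumerate}
\item[(a)] If $\Omega$ and $E$ have the same Dirichlet spectrum, then $\Omega$ is congruent to $E$.
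\item[(b)] If $K,K_0$ are real constants and $(\Omega,K)$, $(E,K_0)$ have the same spectrum, then $\Omega$ is congruent to $E$ and $K=K_0$.
\end{enumerate}
\end{theo}

There are two situations in which convexity is automatic.

\begin{coro}\label{cor}
\textup{(a)} For the boundary conditions of Theorem \ref{main}, an isospectral deformation of an ellipse which is continuous in the $C^2$ topology consists of congruent ellipses.

\textup{(b)} An ellipse of eccentricity at most $1/2$ is determined by its Dirichlet spectrum among all domains.
\end{coro}

We next let the Robin function vary along the boundary. Call a domain or a function \emph{symmetric} if it is invariant under the reflections in both axes of $E$. Vig \cite{Vig18} proved that along a $C^1$ isospectral family of symmetric pairs $(\Omega_\epsilon,K_\epsilon)$ starting at an ellipse, the first variations of the domain and of the Robin function are zero. Part (b) of the next theorem shows that such a family is constant, and that only $K_0$, rather than every $K_\epsilon$, has to be symmetric.

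\begin{theo}\label{robin}
Let $E$ be a noncircular ellipse and $K_0$ a symmetric Robin function. Let $\Omega$ be strictly convex, let $K$ be any Robin function on $\d\Omega$, and suppose that $(\Omega,K)$ and $(E,K_0)$ have the same spectrum.
\begin{enumerate}
\item[(a)] We have $\int_{\d\Omega}(K+\kappa/4)^2ds\ge\int_{\d E}(K_0+\kappa/4)^2ds$, with equality only if an isometry carries $(\Omega,K)$ to $(E,K_0)$.
\item[(b)] If $\Omega$ is symmetric and lies in a sufficiently small $C^\infty$ neighborhood of $E$, which does not depend on $K$, then $\Omega=E$ and $K=K_0$.
\end{enumerate}
\end{theo}

The proof of Theorem \ref{main} recovers the shape from six numbers: the area $|\Omega|$, the perimeter $\ell$, the integral $\int\kappa^2ds$, and the first three Marvizi--Melrose invariants. In the normalization of \cite{So15}, the latter are
\begin{equation}\label{MM}
\begin{gathered}
I_3=\int_{\d\Omega}\kappa^{2/3}ds,\qquad
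I_5=\int_{\d\Omega}\Big(9\kappa^{4/3}+\frac{8\kappa_s^2}{\kappa^{8/3}}\Big)ds,\\
I_7=\int_{\d\Omega}\Big(9\kappa^2+\frac{24\kappa_s^2}{\kappa^2}+\frac{24\kappa_{ss}^2}{\kappa^4}-\frac{144\kappa_s^2\kappa_{ss}}{\kappa^5}+\frac{176\kappa_s^4}{\kappa^6}\Big)ds.
\end{gathered}
\end{equation}
The first ingredient is purely geometric.

\begin{theo}\label{ineq}
If a strictly convex domain $\Omega$ has the same area, perimeter, $I_3$, $I_5$ and $I_7$ as an ellipse $E$, then
$$
\int_{\d\Omega}\kappa^2ds\le\int_{\d E}\kappa^2ds,
$$
with equality only if $\Omega$ is congruent to $E$.
\end{theo}

The second removes a dynamical hypothesis from a theorem of Marvizi and Melrose \cite{MM82}.

\begin{theo}\label{invariance}
Suppose that two strictly convex domains are isospectral, either for Dirichlet conditions or for Robin conditions with arbitrary Robin functions. Then all their Marvizi--Melrose invariants agree. In particular, they have the same $I_3$, $I_5$ and $I_7$.
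\end{theo}

\begin{rema}
Theorem \ref{main} settles, within the strictly convex class, Melrose's conjecture that ellipses are spectrally determined (see \cite[Conjecture 2.1]{Vig18}). We do not prove the conjecture in full: outside of Corollary \ref{cor}, we have not excluded a competitor whose curvature vanishes somewhere. We also do not know whether equality always holds in Theorem \ref{robin}(a).
\end{rema}

\subsection{Schematic outline}
Section \ref{background} discusses earlier work. Section \ref{billiards} recalls the heat and wave trace formulas and proves Theorem \ref{invariance}. In Section \ref{curves}, we rewrite \eqref{MM} in the Lazutkin parameter and prove two inequalities which use the fact that $\d\Omega$ is a closed curve. Section \ref{squares} combines them with a sum of squares identity to prove Theorem \ref{ineq}. This step relies on an inequality for the solution of a linear ordinary differential equation (Lemma \ref{key}), whose proof is postponed to Section \ref{proof of lemma}. The spectral results are deduced in Section \ref{proofs}.

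\section{Background}\label{background}

Kac observed that the disk is spectrally determined, since the area and perimeter are heat invariants. The study of ellipses began with Guillemin and Melrose \cite{GM79a}, who recovered a symmetric Robin function on a fixed ellipse from the spectrum. Hezari and Zelditch \cite{HZ12} proved infinitesimal rigidity under symmetric deformations of the domain for Dirichlet and Neumann conditions, and Vig \cite{Vig18} allowed the domain and the Robin function to move together. Further results on symmetric deformations are due to Hezari \cite{He16}, to Popov and Topalov \cite{PT16}, and, for the length spectrum, to Fierobe, Kaloshin and Sorrentino \cite{FKS25}.

Without symmetry, the strongest results known to us are the following. Hezari and Zelditch \cite{HZ22} proved that ellipses of sufficiently small eccentricity are determined by their Dirichlet or Neumann spectrum among all smooth domains. Koval \cite{Ko21} proved that, outside a countable set of eccentricities, an ellipse is spectrally determined among nearby domains. Both proofs extract rational caustics from the wave trace and then apply a local form of the Birkhoff conjecture, in the line of \cite{ADK16} and \cite{KS18}. A global form of that conjecture has been announced in \cite{OA26}. Its hypothesis is a foliation of a whole neighborhood of the boundary by caustics, which is not known to be detected by the spectrum. We use no version of the Birkhoff conjecture.

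Our approach is closer to that of Marvizi and Melrose \cite{MM82}. They showed that their invariants are spectral under a \emph{noncoincidence condition}, which asks that all periodic orbits of length slightly less than $\ell$ wind once around the boundary. They then obtained uniqueness results for extremals of these invariants. Amiran \cite{Am93} stated a characterization of a family of ellipses by invariants of this kind, but computational errors in that paper were later corrected by Sorrentino \cite{So15}; see also the discussion in \cite{HZ22}. We use Sorrentino's formulas. The Marvizi--Melrose invariants alone do not determine a general domain \cite{BK18}. What makes the ellipse accessible is that it becomes an extremal once they are coupled to the heat invariant $\int\kappa^2ds$.

\section{Billiards and trace invariants}\label{billiards}

\subsection{The heat trace}
As $t\to0^+$,
$$
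\Tr e^{t\Delta}\sim\frac{|\Omega|}{4\pi t}\mp\frac{\ell}{8\sqrt{\pi t}}+\sum_{k\ge0}h_kt^{k/2},
$$
with the upper sign for Dirichlet conditions. In that case \cite{Sm81},
\begin{equation}\label{heatD}
h_0=\frac{\int\kappa\,ds}{12\pi},\quad
h_1=\frac{\int\kappa^2ds}{256\sqrt\pi},\quad
h_2=\frac{\int\kappa^3ds}{315\pi},\quad
h_3=\frac{\int(37\kappa^4-8\kappa_s^2)\,ds}{2^{15}\sqrt\pi}.
\end{equation}
For the problem \eqref{PDE}, the formulas of \cite{BG90} give
\begin{equation}\label{heatR}
h_0=\frac1{12\pi}\int(\kappa+6K)\,ds,\qquad
h_1=\frac1{256\sqrt\pi}\int\big(\kappa^2+64(K+\kappa/4)^2\big)ds.
\end{equation}

\subsection{The wave trace}\label{wave}
Let $\Omega$ be strictly convex. We use three known facts.

\smallskip
\noindent\textbf{(W1)} \cite{AM77}, \cite{GM79b}. The singular support of $\Tr\cos t\sqrt{-\Delta}$ in $t>0$ consists of lengths of periodic billiard orbits and multiples of $\ell$.

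\smallskip
\noindent\textbf{(W2)} \cite{MM82}. For $j\ge j_0(\Omega)$, each $s\in\d\Omega$ is the base point of a unique billiard loop with $j$ links which winds once counterclockwise. Its length $\Psi_j(s)$ is smooth, and the critical points of $\Psi_j$ correspond to the periodic orbits of rotation number $1/j$. The range $\Lambda_j=[t_j,T_j]$ of $\Psi_j$ satisfies
$$
T_j-t_j=O(j^{-\infty}),\qquad T_j\sim\ell+\sum_{k\ge1}c_kj^{-2k}.
$$
The $c_k$ are the Marvizi--Melrose invariants. By \cite[Theorem 1]{So15},
$$
c_1=-\frac{I_3^3}{24},\qquad c_2=\frac{I_3^4I_5}{144\cdot5!},\qquad c_3=-\frac{I_3^5(14I_5^2-81I_3I_7)}{25920\cdot7!}.
$$

\smallskip
\noindent\textbf{(W3)} \cite[Section 6]{MM82}, \cite{Vig19}. Call $j\ge j_0$ \emph{clear} if $\Lambda_j$ contains the length of no periodic orbit other than those in (W2) with $j$ links. If $j$ is clear and $\chi$ is a cutoff equal to $1$ near $\Lambda_j$, supported away from $0$, $\ell$ and the lengths of all other orbits, then as $\lambda\to+\infty$,
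\begin{equation}\label{trace}
\int e^{-i\lambda t}\chi(t)\Tr\cos t\sqrt{-\Delta}\,dt
=\zeta_j\lambda^{1/2}\Big(\int_{\d\Omega}e^{-i\lambda\Psi_j(s)}a_j(s)\,ds+O(\lambda^{-1})\Big).
\end{equation}
Here $|\zeta_j|=1$ and $a_j$ is smooth and positive.

\smallskip
The right side of \eqref{trace} is the contribution of the orbits of rotation number $1/j$, with the order of the symbol as corrected in \cite{Vig19}. The noncoincidence condition serves in those papers to make every large $j$ clear. Passing from Dirichlet to Robin conditions changes the principal symbol only by the sign $(-1)^j$; see \cite{GM79b} and \cite[Proposition 5.1]{Vig18}. The threshold $j_0$ and the constants in (W2) come from the normal form of the billiard map at the boundary, and are uniform under $C^\infty$ small perturbations of $\Omega$. The same uniformity holds in the next lemma.

\begin{lemm}\label{bounded}
There is $J\ge j_0$ such that a periodic orbit of length at most $3\ell/2$ with $j>J$ links has rotation number $1/j$, up to orientation. The links of the remaining periodic orbits of length at most $3\ell/2$ have lengths bounded away from zero.
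\end{lemm}

\begin{proof}
Let $l_i$ be the lengths of the links and $\omega_i\in(0,\pi/2]$ their initial angles with the boundary. By strict convexity, $l_i\asymp\omega_i$ and $|\omega_{i+1}-\omega_i|=O(\omega_i^2)$, so $\omega_{i+1}\le(1+O(l_i))\omega_i$. Since $\sum l_i\le3\ell/2$, all the angles are comparable to one another, and hence are $O(1/j)$. If they are small, the orbit moves in one direction along $\d\Omega$, and it can close up only if they are also bounded below by a multiple of $1/j$. This gives the second assertion. For large $j$, each link has $1+O(j^{-2})$ times the length of the arc it cuts off, so the winding number is $1$.
\end{proof}

The following lemma is a variant of an argument of Hezari and Zelditch \cite{HZ22}.

\begin{lemm}\label{constant}
Let $j$ be clear. If the left side of \eqref{trace} equals $\lambda^{1/2}(ce^{-i\lambda T}+O(\lambda^{-1}))$ for some $c\in\mathbb C$ and $T\in\R$, then $\Psi_j\equiv T$ and $c\ne0$. In particular, $\Lambda_j$ meets the singular support of the wave trace whenever $j$ is clear.
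\end{lemm}

\begin{proof}
Let $\mu$ be the pushforward of $a_j\,ds$ under $\Psi_j$. Then $e^{i\lambda T}\widehat\mu(\lambda)=c/\zeta_j+O(\lambda^{-1})$, and averaging in $\lambda$ gives $c/\zeta_j=\mu(\{T\})$. The real measure $\mu-\mu(\{T\})\delta_T$ has Fourier transform $O(|\lambda|^{-1})$, so it has a density in $L^2$. On the other hand, $|\Psi_j'|^2\le2\|\Psi_j''\|_\infty(T_j-\Psi_j)$. If $\Psi_j$ were not constant, the density would therefore be at least a positive multiple of $(T_j-t)^{-1/2}$ almost everywhere on $\Lambda_j$, and this function is not in $L^2$. Hence $\mu$ is a positive point mass, which must sit at $T$. If the trace were smooth near $\Lambda_j$, the hypothesis would hold with $c=0$.
\end{proof}

\subsection{Proof of Theorem \ref{invariance}}
The idea is that orbits with boundedly many reflections have too few lengths to obscure most of the $\Lambda_j$. We use Yomdin's quantitative Sard theorem \cite{Yo83}: the critical values of a real $C^k$ function on a closed ball in $\R^n$ can be covered by $O(r^{-n/k})$ intervals of length $r$.

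Let $\Omega$ and $\widetilde\Omega$ be the two domains. They have the same perimeter $\ell$. Choose $J$ as in Lemma \ref{bounded} for both, and let $\mathcal B$ be the set of lengths, not exceeding $3\ell/2$, of periodic orbits of either domain with at most $J$ links. These are critical values of finitely many smooth perimeter functions on compact sets of polygons. Thus $\mathcal B$ can be covered by $O(r^{-1/6})$ intervals of length $r$.

Since $c_1<0$, the gaps between the intervals $\Lambda_j$ with $n\le j\le2n$ are at least a constant times $n^{-3}$ for large $n$. So only $O(n^{1/2})$ of these intervals meet $\mathcal B$. Consequently there is a set $G$ of integers of density one such that each $j\in G$ is clear for $\Omega$ and $\Lambda_j\cap\mathcal B=\emptyset$.

For $j\in G$, Lemma \ref{constant} gives a singularity of the common wave trace in $\Lambda_j$. By (W1) for $\widetilde\Omega$, it lies in some $\widetilde\Lambda_{j'}$. As $j\to\infty$ we have $j'\to\infty$ and $c_1j^{-2}\sim\widetilde c_1j'^{-2}$, so $j'/j\to(\widetilde c_1/c_1)^{1/2}$. Hence
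\begin{equation}\label{match}
T_j=\widetilde T_{j'}+O(j^{-\infty}),\qquad j\in G.
\end{equation}
In particular, $j\mapsto j'$ is injective for large $j$. As $G$ has density one, this forces $\widetilde c_1/c_1\ge1$. Exchanging the domains gives $\widetilde c_1=c_1$. Now \eqref{match} yields $j^{-2}-j'^{-2}=O(j^{-4})$, so $j'=j$ for large $j\in G$. Then \eqref{match} gives $c_k=\widetilde c_k$ for every $k$. \qed

\section{Two inequalities for closed curves}\label{curves}

\subsection{The Lazutkin parameter}
Let $\Omega$ be strictly convex and let $\theta$ be the angle of the outward normal. Put
$$
w=\kappa^{1/3},\qquad dx=w^2ds,\qquad\text{so that}\quad d\theta=w\,dx.
$$
Primes denote derivatives in $x$, and integrals without limits are taken once around the boundary. We have $I_3=\int dx$ and $\ell=\int w^{-2}dx$. Define
$$
M=\int w^2dx,\quad N=\int w^4dx,\quad D=\int w'^2dx,\quad
R=\int\frac{w'^2}{w^2}\,dx,\quad H=\int\frac{w''^2}{w^2}\,dx.
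$$
Then
\begin{equation}\label{rewritten}
\int\kappa^2ds=N,\qquad I_5=9(M+8R),\qquad I_7=9N+216(H+D).
\end{equation}
Only the last formula needs comment. With $\xi=w'/w$ and $V=w''/w=\xi'+\xi^2$, we have $\kappa_s=3w^5\xi$ and $\kappa_{ss}=3w^7(4\xi^2+V)$. The first two terms of $I_7$ give $9N+216D$. The other three give $\int(216V^2-2160\xi^2\xi')\,dx=216H$.

For the rest of Sections \ref{curves} and \ref{squares}, fix an ellipse $E$ with semiaxes $a>b$. On $\d E$, the function $w$ is $(ab)^{-2/3}$ times the support function, so
\begin{equation}\label{ellipse}
w^2=p^2\cos^2\theta+q^2\sin^2\theta,\qquad p=a(ab)^{-2/3},\quad q=b(ab)^{-2/3}.
\end{equation}
Set $A=p^2+q^2$, $B=p^2q^2$ and
$$
W(w)=(p^2-w^2)(w^2-q^2)=-w^4+Aw^2-B.
$$
Differentiating \eqref{ellipse} shows that $w'^2=W$ and $w''=W_w/2$ on $\d E$. On a general boundary, we measure the failure of these equations by
$$
P=w'^2-W(w),\qquad f=\frac{w''}{w}+2w^2-A.
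$$
For a weight $g=g(w)$, we also put
$$
S(g)=\int g(w)\big(w'^2+W(w)\big)dx.
$$
The constants $p,q,A,B$ always refer to $E$. For any functional $F$ of the domain, we write $[F]=F(\Omega)-F(E)$.

\subsection{An affine inequality}

\begin{lemm}\label{affine}
If $|\Omega|=|E|$, then $[S(1/w)]\ge0$, with equality only if $\Omega$ is an ellipse.
\end{lemm}

\begin{proof}
Let $\sigma=\int w\,ds=\int w^{-2}d\theta$ be the affine perimeter. Then
$$
S(1/w)=\int(w_\theta^2-w^2)\,d\theta+2\pi A-B\sigma.
$$
Minkowski's mixed area inequality \cite{Sc14} states that $2|\Omega|\int(h^2-h_\theta^2)\,d\theta\le(\int h\,ds)^2$ for every support function $h$. The difference of the two sides is unchanged when a multiple of the support function of $\Omega$ is added to $h$. So the inequality holds for every smooth $h$, with equality for such multiples. Taking $h=w$ gives
$$
S(1/w)\ge2\pi A-B\sigma-\frac{\sigma^2}{2|\Omega|},
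$$
with equality for $E$. It remains to apply the affine isoperimetric inequality $\sigma^3\le8\pi^2|\Omega|$, in which equality characterizes ellipses \cite{Sc14}.
\end{proof}

\subsection{A conformal inequality}
The functional $R-M$ is invariant under M\"obius transformations of the circle of normals. We use this invariance to balance $w$, in the spirit of Hersch's normalization in eigenvalue problems, and then symmetrize.

\begin{lemm}\label{conformal}
If $[\ell]=[I_3]=0$, then $[R-M]\ge0$.
\end{lemm}

\begin{proof}
In terms of $z=\sqrt w$,
$$
R-M=\mathcal E(z):=\int_0^{2\pi}(4z_\theta^2-z^2)\,d\theta,\qquad I_3=\int_0^{2\pi}z^{-2}d\theta,\qquad\ell=\int_0^{2\pi}z^{-6}d\theta.
$$
Since $E$ is not a disk, H\"older's inequality gives $\ell>I_3^3/4\pi^2$. Let $\mathcal A$ be the set of positive, $\pi$-periodic $H^1$ functions with $\int_0^{2\pi}z^{-2}=I_3$ and $\int_0^{2\pi}z^{-6}\ge\ell$. It contains no constants. We show first that $(R-M)(\Omega)\ge\inf_{\mathcal A}\mathcal E$, and then that $E$ attains this infimum.

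\emph{Step 1: balancing.} Let $l(\theta)=l_0+\mathbf l\cdot(\cos\theta,\sin\theta)$ with $l_0>0$ and $l_0^2-|\mathbf l|^2=1$. Put $\widetilde w=w/l$, regarded as a function of the same variable $x$. Then $\int\widetilde w\,dx=\int d\theta/l=2\pi$. Since $\d\Omega$ is closed, $\int l\,ds=l_0\ell$, and therefore
\begin{equation}\label{longer}
\int\widetilde w^{-2}dx=\int l^2ds\ge l_0^2\ell\ge\ell.
\end{equation}
We also have $(\log\widetilde w)'=w_\theta-wl_\theta/l$ and $2ll_{\theta\theta}-l_\theta^2=1-l^2$. Integrating by parts,
$$
\widetilde R=R+\int w\,\frac{2ll_{\theta\theta}-l_\theta^2}{l^2}\,d\theta=R+\widetilde M-M.
$$

Choose $l$ to minimize $\max\widetilde w/\min\widetilde w$. This is possible because the ratio tends to infinity with $|\mathbf l|$. By \eqref{longer}, $\widetilde w$ is not constant. Its maximum set and its minimum set, viewed in the circle of normals, cannot be separated by a line. Otherwise we could add to $l$ a small affine function which is positive on the first set and negative on the second, and after renormalizing obtain a smaller ratio. Hence two maximum points alternate with two minimum points, and $\widetilde w$ takes each intermediate value at least four times.

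\emph{Step 2: rearrangement.} Regard $\widetilde z=\widetilde w^{1/2}$ as a $2\pi$-periodic function of $\widetilde\theta$, where $d\widetilde\theta=\widetilde w\,dx$, and let $\mu(t)=|\{\widetilde z>t\}|$. Let $z^*$ be the Lipschitz function with the same distribution which is even, $\pi$-periodic and decreasing on $[0,\pi/2]$. The coarea formula and the Cauchy--Schwarz inequality give
$$
\int\widetilde z_{\widetilde\theta}^{\,2}\,d\widetilde\theta=\int\sum_{\widetilde z=t}|\widetilde z_{\widetilde\theta}|\,dt\ge\int\frac{16\,dt}{|d\mu/dt|}=\int(z^*_\theta)^2d\theta,
$$
where $t$ runs over the range of $\widetilde z$. Thus $z^*\in\mathcal A$ and $R-M=\mathcal E(\widetilde z)\ge\mathcal E(z^*)$.

\emph{Step 3: the minimizer.} For $z\in\mathcal A$, we have $\min z^2\le2\pi/I_3$. Also $\int(z-\min z)^2\le\int z_\theta^2$, by Wirtinger's inequality on intervals of length $\pi$. So $\mathcal E(z)\ge2\int z_\theta^2-O(1)$, and a minimizing sequence is bounded in $H^1$. It is also bounded away from zero. Indeed, if the minimum is attained at $\theta_0$, then $z\le\min z+O(|\theta-\theta_0|^{1/2})$, which would make $\int z^{-2}$ unbounded if $\min z\to0$. Hence a minimizer $z$ exists.

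Since $z$ is not constant, the two constraints have independent differentials. Thus $z$ is a smooth critical point of $\mathcal E+A_1\int z^{-2}-B_1\int z^{-6}$ for some multipliers $A_1,B_1$, with $B_1=0$ unless $\int z^{-6}=\ell$. The rearrangement of Step 2 takes minimizers to minimizers, so we may assume that $w=z^2$ decreases on $[0,\pi/2]$ from its maximum $p_1$ to its minimum $q_1$. The first integral of the Euler--Lagrange equation is
$$
(ww_\theta)^2=-w^4+C_1w^3+A_1w^2-B_1
$$
for a constant $C_1$. This quartic vanishes at $p_1$ and $q_1$ and has no linear term. It therefore equals
$$
U_\tau(w)=(p_1-w)(w-q_1)\big(w^2+\tau((p_1+q_1)w+p_1q_1)\big),\qquad\tau=B_1/(p_1q_1)^2,
$$
and $\int_{q_1}^{p_1}wU_\tau^{-1/2}dw=\pi/2$. This integral is strictly decreasing in $\tau$. For $\tau=1$, we have $U_1=(p_1^2-w^2)(w^2-q_1^2)$ and the integral equals $\pi/2$. Hence $\tau=1$. It follows that $B_1\ne0$ and that $w$ has the form \eqref{ellipse}. So the minimizer comes from an ellipse with the same $\ell$ and $I_3$ as $E$.

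Such an ellipse is congruent to $E$, as observed in \cite{So15}. To check this, take $w^2$ proportional to $1+t\cos2\theta$ with $0<t<1$, and put $m_k=\int(1+t\cos2\theta)^{-k/2}d\theta$. Then $\ell/I_3^3=m_3/m_1^3$, and
$$
t\frac{d}{dt}\log\frac{m_3}{m_1^3}=\frac32\Big(\frac{m_5}{m_3}-\frac{m_3}{m_1}\Big)>0
$$
by the Cauchy--Schwarz inequality.
\end{proof}

\section{Converting the invariants into a sum of squares}\label{squares}

\subsection{The identity}
Let $\psi=\psi(w)$ be smooth on $(0,\infty)$. Using $P'=2ww'f$ and $w''=wf+W_w/2$, we compute
\begin{align*}
(\psi w'P)'&=\psi_wP^2+3w\psi fP+(\psi_wW+\tfrac12\psi W_w)P+2w\psi Wf,\\
(2\psi Ww')'&=2(\psi_wW+\psi W_w)w'^2+\psi WW_w+2w\psi Wf.
\end{align*}
Subtracting and integrating gives, on every strictly convex boundary,
\begin{equation}\label{identity}
S(g)=\int\big(3w\psi fP+\psi_wP^2\big)dx,\qquad\text{where}\quad g=W\psi_w+\tfrac32W_w\psi.
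\end{equation}
On the ellipse, $S(g)=8\int_q^pg\sqrt W\,dw$, while the right side of \eqref{identity} vanishes. This leads us to the weights
$$
g=\alpha\Big(1-\frac{w_*}{w}\Big),\qquad w_*=\int_q^p\sqrt W\,dw\Big/\int_q^p\sqrt W\,\frac{dw}w,
$$
for which $S(g)=0$ on $E$.

\begin{lemm}\label{wstar}
We have $D(E)=\pi(p-q)^2w_*$ and
$$
\max\Big\{\sqrt{pq},\ \frac4{3\pi}(p+q)\Big\}\le w_*\le\frac{p+q}2.
$$
\end{lemm}

\begin{proof}
Taking $w^2$ as the variable shows that the denominator of $w_*$ is $\pi(p-q)^2/4$. The numerator is $D(E)/4$. Substituting $w=q+t(p-q)$ in the numerator, we find
$$
w_*=\frac4\pi\int_0^1\sqrt{t(1-t)}\,\sqrt{(p+w)(q+w)}\,dt.
$$
The second root lies between $\sqrt{pq}+w$ and $(p+q)/2+w$. This gives $\sqrt{pq}\le w_*\le(p+q)/2$. Since $p+w=(1+t)p+(1-t)q$ and $q+w=tp+(2-t)q$, the Cauchy--Schwarz inequality also bounds that root below by $p\sqrt{t(1+t)}+q\sqrt{(1-t)(2-t)}$. The remaining bound follows from $\int_0^1t\sqrt{1-t^2}\,dt=1/3$.
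\end{proof}

The following lemma is proved in Section \ref{proof of lemma}.

\begin{lemm}\label{key}
Let $\alpha\in\{4,5\}$. The equation $W\psi_w+\frac32W_w\psi=\alpha(1-w_*/w)$ has a smooth solution on $(0,\infty)$. It satisfies
$$
\psi_w\ge\tfrac94w^2\psi^2
$$
for all $w>0$ if $\alpha=4$, and for $0<w<\frac{15}4w_*$ if $\alpha=5$.
\end{lemm}

With this $\psi$, the identity \eqref{identity} becomes
$$
\int f^2dx+S(g)=\int\Big(\big(f+\tfrac32w\psi P\big)^2+\big(\psi_w-\tfrac94w^2\psi^2\big)P^2\Big)dx.
$$
Since $S(g)=\alpha[S(1)]-\alpha w_*[S(1/w)]$, we conclude that
\begin{equation}\label{basic}
\int f^2dx+\alpha[S(1)]\ge\alpha w_*[S(1/w)].
\end{equation}
This holds for every strictly convex $\Omega$ when $\alpha=4$. When $\alpha=5$, it holds provided that $\max w<\frac{15}4w_*$.

\subsection{Proof of Theorem \ref{ineq}}
If $E$ is a disk, the isoperimetric inequality suffices. Otherwise, assume that $[N]\ge0$. We must show that $\Omega$ is congruent to $E$. By \eqref{rewritten} and Lemma \ref{conformal},
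\begin{equation}\label{relations}
[M]=-8[R],\qquad[H]+[D]=-\tfrac1{24}[N],\qquad[R]\ge0.
\end{equation}
Expand $f^2$, using $\int(w''/w)\,dx=R$ and $\int ww''dx=-D$. As $f=0$ on $\d E$ and $[I_3]=0$, we obtain
$$
\int f^2dx=[H]-4[D]+4[N]-2A[R]-4A[M],\qquad[S(1)]=[D]-[N]+A[M].
$$

We first use $\alpha=4$ to bound the curvature. By \eqref{basic} and Lemma \ref{affine}, $[H]\ge2A[R]\ge0$. So \eqref{relations} gives $[D]\le0$ and $[M]\le0$. From \eqref{ellipse}, $M(E)=\int w\,d\theta\le4(p+q)$. Thus, on $\d\Omega$,
$$
\max w^2-\min w^2\le\int|ww'|\,dx\le\sqrt{MD}\le(p-q)\Gamma,\qquad\Gamma=2\sqrt{\pi(p+q)w_*}.
$$
Also $\min w^2\le I_3/\ell$. Evaluating this ratio on $E$ and using Chebyshev's integral inequality,
$$
\frac{I_3}\ell=\frac{\int_{\d E}w^{-1}d\theta}{\int_{\d E}w^{-3}d\theta}\le\frac{2\pi}{\int_{\d E}w^{-2}d\theta}=pq.
$$
Lemma \ref{wstar} gives $\Gamma\ge p+q$, so $pq\le2q\Gamma$. It also gives $p+q\le3\pi w_*/4$. Hence
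$$
\max w^2\le(p+q)\Gamma\le\frac{3\sqrt3\,\pi^2}4w_*^2<13w_*^2<\Big(\frac{15}4w_*\Big)^2.
$$

We may therefore take $\alpha=5$ in \eqref{basic}. By \eqref{relations}, the result is
$$
-\tfrac{25}{24}[N]-10A[R]\ge5w_*[S(1/w)].
$$
The left side is nonpositive, so Lemma \ref{affine} shows that $\Omega$ is an ellipse. It has the same area and perimeter as $E$, and is thus congruent to $E$. \qed

\section{Proofs of the spectral results}\label{proofs}

\subsection{Proof of Theorem \ref{main}}
The heat trace shows that $\Omega$ and $E$ have the same area and perimeter. In case (a), they have the same $\int\kappa^2ds$ by \eqref{heatD}. In case (b), recall that $\int\kappa\,ds=2\pi$. The coefficient $h_0$ in \eqref{heatR} gives $K=K_0$, and then $h_1$ gives equality of $\int\kappa^2ds$. Theorems \ref{invariance} and \ref{ineq} complete the proof. \qed

\subsection{Proof of Corollary \ref{cor}}
For (a), the set of parameters at which the domain is congruent to $E$ is closed. It is open by Theorem \ref{main}, since strict convexity is a $C^2$ open condition.

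For (b), let $\Omega$ be isospectral to $E$. It is simply connected, by the formula for $h_0$. Scale so that $\ell=2\pi$, write $\langle\cdot\rangle$ for the arclength average, and put $u=\kappa-1$. By \eqref{heatD}, $\langle u\rangle=0$, and the two domains share the values of $\langle u^2\rangle$ and $37\langle u^4\rangle-8\langle u_s^2\rangle$.

We estimate these on $E$, whose eccentricity is $e\le1/2$. The ratio $r=\kappa_{\max}/\kappa_{\min}$ is at most $(4/3)^{3/2}<1.54$. Since $a\ge1$, we have $\kappa_{\max}=a/b^2\le4/3$. Using \eqref{ellipse} for the second estimate,
$$
\langle u^2\rangle\le(\kappa_{\max}-1)(1-\kappa_{\min})\le\frac{(r-1)^2}{4r}<\frac1{21},\qquad
\langle u_s^2\rangle=\frac1{2\pi}\int\kappa\kappa_\theta^2\,d\theta\le\frac98\kappa_{\max}^3e^4\le\frac16.
$$
Now let $m=\max|u|$ on $\d\Omega$. As $u$ has a zero, $m^2\le\int|uu_s|\,ds$. Therefore
$$
m^4\le4\pi^2\langle u^2\rangle\langle u_s^2\rangle\le\frac{40}{21}\Big(\frac16+\frac{37}{8}\cdot\frac{m^2}{21}\Big).
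$$
If $m\ge1$, the right side is less than $3m^2/4$, which is impossible. So $\kappa>0$ and Theorem \ref{main} applies. \qed

\subsection{Proof of Theorem \ref{robin}(a)}\label{parta}
We recall some facts on elliptical billiards; see \cite{GM79a} and \cite[Section 5]{Vig18}. Parametrize $\d E$ by $(a\cos\phi,b\sin\phi)$ and put $C(\phi)=a^2\sin^2\phi+b^2\cos^2\phi$. The orbits of rotation number $1/j$ all have the same length $T_j(E)$ and are tangent to one confocal ellipse, with parameter $\lambda_j\asymp1/j$. Their angles with the boundary satisfy $\sin\omega=\lambda_j/\sqrt C$. On these orbits, the billiard map is translation by $1/j$ in a coordinate $\tau_j\in\R/\Z$. Here $\tau_j(0)=0$ and $d\tau_j$ is a constant multiple of $(C-\lambda_j^2)^{-1/2}d\phi$.

We will twice use the following observation of Guillemin and Melrose. If $u\in L^2(\d E)$ and $\int u\,d\tau_j=0$ for all large $j$, then $u$ is orthogonal to all symmetric functions. Indeed, $\int u\,(C-\lambda^2)^{-1/2}d\phi$ is analytic near $\lambda=0$ and vanishes at the $\lambda_j$, so $\int uC^{-k-1/2}d\phi=0$ for all $k\ge0$. Since $C$ separates the points of $[0,\pi/2]$, the Stone--Weierstrass theorem applies.

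The inequality in (a) follows from \eqref{heatR} and Theorems \ref{invariance} and \ref{ineq}. In the case of equality, we may assume that $\Omega=E$. By \cite{GM79a}, the spectrum of $(E,K)$ determines $\int K(\sin\omega)^{-1}d\tau_j$ for large $j$. This is the first term of the singularity at $T_j(E)$ which involves $K$, and its computation does not require $K$ to be symmetric. By the observation above, $K-K_0$ is orthogonal to symmetric functions. Hence, in $L^2(ds)$,
$$
\|K+\kappa/4\|^2=\|K_0+\kappa/4\|^2+\|K-K_0\|^2,
$$
and $K=K_0$. \qed

\subsection{Proof of Theorem \ref{robin}(b)}
By \eqref{heatR} and the last paragraph, it suffices to show that $\Omega=E$. The splitting of frequencies below follows \cite{ADK16} and \cite{KS18}.

Suppose that there is a sequence of symmetric domains $\Omega\ne E$ converging to $E$ in $C^\infty$, each isospectral to $(E,K_0)$ for some Robin function. We suppress the index, and all constants are uniform along the sequence. Write $\d\Omega$ as the normal graph of a function $\rho$ over $\d E$, and put
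$$
u=\rho/\sqrt C,\qquad\epsilon=\|u\|_{L^2},\qquad\eta=\epsilon^{9/10}.
$$
Since $\rho$ is bounded in every $C^k$, interpolation gives $\|\rho\|_{C^5}=O(\eta)$. We consider $j$ in the range $j_1\le j\le\epsilon^{-1/10}$, where $j_1$ is a large constant.

\emph{Step 1: the loop function of $\Omega$ is $\Psi_j\equiv T_j(E)$.} An orbit of $\Omega$ with at most $J$ links and length at most $3\ell/2$ projects to a polygon inscribed in $E$. The length changes by $O(\eta)$, and the gradient of the perimeter at this polygon is $O(\eta)$. By Lemma \ref{bounded}, these polygons lie in a compact set on which the perimeter is real analytic. It has finitely many critical values there, and by {\L}ojasiewicz's gradient inequality the length of the orbit is within $O(\eta)$ of one of them. So this length is either $\ell+O(\eta)$ or stays a fixed distance from $\ell$.

For every $i>J$, the number $T_i(\Omega)$ is the maximal perimeter of an inscribed convex $i$-gon, and hence equals $T_i(E)+O(\eta)$. Thus $\Lambda_i(\Omega)$ lies within $O(\eta+i^{-4})$ of $T_i(E)$. In our range $\eta\le j^{-9}$, whereas $T_{j+1}(E)-T_j(E)\asymp j^{-3}$. It follows that $j$ is clear for both domains, and that one cutoff $\chi$ can be used in \eqref{trace} for both. The loop function of $E$ is constant, so Lemma \ref{constant} proves the claim.

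\emph{Step 2: linearization.} Fix an orbit of $E$ of rotation number $1/j$, with arclength coordinates $s_0,\dots,s_{j-1}$. The Hessian of the perimeter at this orbit is cyclically tridiagonal, with off-diagonal entries $b_i=\sin\omega_i\sin\omega_{i+1}/l_i\asymp1/j$. It annihilates the vector $\xi_i=ds_i/d\tau_j\asymp1$ tangent to the family of orbits. Its quadratic form is therefore
$$
-\sum_ib_i\xi_i\xi_{i+1}\Big(\frac{v_{i+1}}{\xi_{i+1}}-\frac{v_i}{\xi_i}\Big)^2,
$$
which is at most $-cj^{-3}|v|^2$ on the subspace $v_0=0$, for some $c>0$.

For $v$ in this subspace, let $\mathcal L(v)$ be the perimeter of the polygon in $\Omega$ whose vertices lie over the points $s_i+v_i$. The length of a chord is smooth in its ordered endpoints up to the diagonal, and it changes by $O(\eta)$ in $C^2$ on passing from $E$ to $\Omega$. So $\nabla^2\mathcal L\le-cj^{-3}/2$ on a ball $|v|\le c'j^{-3}$, while $|\nabla\mathcal L(0)|=O(j^{1/2}\eta)=o(j^{-6})$. Hence $\mathcal L$ has a maximum inside the ball, with value $\mathcal L(0)+O(j^4\eta^2)$. The maximizing polygon is a billiard loop, so by Step 1 this value is $T_j(E)$. Expanding each chord also gives
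$$
\mathcal L(0)=T_j(E)+2\sum_i\rho(s_i)\sin\omega_i+O(\eta^2).
$$
Thus $j^{-1}\sum_iu(s_i)=O(j^4\eta^2)$. Integrating over the family of orbits, we obtain
\begin{equation}\label{melnikov}
\int u\,e^{2\pi ik\tau_j}d\tau_j=O(j^4\eta^2),\qquad k=0,\pm j.
\end{equation}

\emph{Step 3: compactness.} We have $\tau_j=\tau_\infty+O(j^{-2})$ in $C^1$, where $\tau_\infty$ corresponds to $\lambda=0$. By \eqref{melnikov}, the Fourier coefficients of $u$ in the coordinate $\tau_\infty$ satisfy $\widehat u(\pm j)=O(\epsilon/j+j^4\eta^2)$ in our range. The frequencies above $\epsilon^{-1/10}$ contribute $O(\epsilon^4)$ to $\sum|\widehat u|^2$, since $u$ is bounded in $H^{20}$. So for every $n\ge j_1$,
$$
\epsilon^{-2}\sum_{|j|\ge n}|\widehat u(j)|^2=O(n^{-1}+\epsilon^{7/10}).
$$
A subsequence of $u/\epsilon$ therefore converges in $L^2$ to a symmetric function $u_\infty$ of norm one. By \eqref{melnikov} with $k=0$, we have $\int u_\infty\,d\tau_j=0$ for all $j\ge j_1$. This contradicts the observation in Section \ref{parta}. \qed

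\section{Proof of Lemma \ref{key}}\label{proof of lemma}

We derive a first order equation for the difference of the two sides of the inequality. We then show that the signs in this equation leave no room for a zero.

\subsection{Notation}
Let $g=\alpha(1-w_*/w)$ and define
$$
\psi(w)=|W(w)|^{-3/2}\int_q^w\operatorname{sgn}(W(t))\,|W(t)|^{1/2}g(t)\,dt.
$$
By the choice of $w_*$, the lower limit can be replaced by $p$. For $c\in\{p,q\}$, the substitution $t=c+\tau(w-c)$ shows that $\psi$ is smooth across the simple zero $c$ of $W$. It solves the equation. Since $g$ changes sign once, from negative to positive at $w_*\in(q,p)$, we have $\psi<0$ everywhere. Put
$$
y=-\tfrac32w^3\psi>0,\qquad Z=w^4\psi_w-y^2,
$$
and introduce the scale invariant quantities
$$
\gamma=\frac{w_*}w,\qquad\beta=\frac B{w^4},\qquad\delta=\frac A{w^2}-2,\qquad v=\frac W{w^4}=\delta+1-\beta.
$$
Thus $g=\alpha(1-\gamma)$. Set $\gamma_4=0$ and $\gamma_5=4/15$. From now on, we work on the interval of $w$ where $\gamma>\gamma_\alpha$. We will show that $Z>0$ there. By Lemma \ref{wstar},
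\begin{equation}\label{bounds}
\beta\le\gamma^4,\qquad r:=\delta-2(\gamma^2-1)=\frac{A-2w_*^2}{w^2}\ge\frac{(p-q)^2}{2w^2}\ge\frac v2.
\end{equation}
In particular, $r>0$.

The equation for $\psi$ reads
\begin{equation}\label{Q}
vZ=-Q(y),\qquad Q(t)=vt^2-2\delta t-g=-t(2r-vt)+(\gamma-1)\big(\alpha-4t(\gamma+1)\big).
\end{equation}
By \eqref{bounds}, $2r-vt>0$ for $0<t<1$. At the level $y_0=\alpha/8\in\{\frac12,\frac58\}$, we thus have
\begin{equation}\label{barrier}
Q(y_0)=-y_0(2r-vy_0)-\tfrac\alpha2(\gamma-1)^2<0.
\end{equation}

Let a dot denote $w\,d/dw$. Then
$$
\dot v=2\delta-4v,\qquad\dot\delta=-2\delta-4,\qquad\dot g=\alpha-g,\qquad\dot y=3y-\tfrac32(y^2+Z).
$$
Differentiating \eqref{Q} gives
$$
v\dot Z+(5\delta-4v-3vy)Z=\alpha-g-8y+\delta y(2-5y)+(3y-2)vy^2.
$$
Substituting $vy^2=g+2\delta y-vZ$ in the last term, we arrive at
\begin{equation}\label{F}
v\dot Z+(5\delta-6v)Z=F,\qquad F=\alpha-8y+3g(y-1)-\delta y(2-y).
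\end{equation}

\subsection{The sign of $F$}

\begin{lemm}\label{two}
We have $y<2$ on $(q,p)$.
\end{lemm}

\begin{proof}
The function $\psi_0=-\frac43w^{-3}$ corresponds to $y=2$ and solves the equation with right side $4(1-\beta)$. Hence, on $[q,p]$,
$$
(\psi-\psi_0)W^{3/2}=\int_q^wk\sqrt W\,dt,\qquad k=\alpha(1-\gamma)-4(1-\beta),
$$
and the integral vanishes at $w=p$. At that point $1/4<\gamma<1$, so $k\le5(1-\gamma)-4(1-\gamma^4)<0$. Since $\beta$ is a positive multiple of $\gamma^4$, the function $k$ is strictly convex in $\gamma$. It therefore changes sign exactly once on $(q,p)$, from positive to negative as $w$ increases. Thus $\psi>\psi_0$ on $(q,p)$.
\end{proof}

\begin{lemm}\label{sign}
At a point where $Q(y)=0$, one of the following holds:
\begin{enumerate}
\item[(i)] $y<y_0$, $w<w_*$ and $F>0$;
\item[(ii)] $y>y_0$, $w>q$ and $F<0$.
\end{enumerate}
\end{lemm}

\begin{proof}
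By \eqref{barrier}, $y\ne y_0$. Suppose first that $y<y_0$. Then \eqref{Q} gives
$$
0<y(2r-vy)=(\gamma-1)\big(\alpha-4y(\gamma+1)\big).
$$
The right side would be nonpositive if $\gamma\le1$. So $\gamma>1$ and $g<0$. From the same equation and \eqref{bounds},
$$
vy(1-y)\le(\gamma-1)(\alpha-8y)\le|g|(1-y).
$$
Hence $2\delta y=vy^2+|g|\le|g|(1+y)$, and
$$
F\ge\alpha-8y+\tfrac12|g|(4-7y+y^2)>0,
$$
because $4-7y+y^2\ge1/64$ on $[0,5/8]$. This is (i).

Suppose next that $y>y_0$ and $\gamma\ge1$. Then $Q(0)=|g|\ge0$, $Q(y_0)<0$ and $Q(y)=0$. So $v>0$, which means $q<w<p$, and $y$ is the larger root of $Q$. It follows that $vy^2\ge|g|$, and hence $\delta y\ge|g|$. As $y<2$ by Lemma \ref{two},
$$
F\le\alpha-8y+|g|(1-2y)<0.
$$

Finally, suppose that $y>y_0$ and $\gamma<1$, so that $w>w_*>q$. The equation $Q(y)=0$ gives $\delta y(2-y)=(1-\beta)y^2-g$. With \eqref{bounds}, this yields
$$
F\le\alpha-8y+\alpha(1-\gamma)(3y-2)-(1-\gamma^4)y^2.
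$$
For fixed $y$, the right side is convex in $\gamma$. At $\gamma=1$ it equals $\alpha-8y<0$. At $\gamma=\gamma_\alpha$ it equals $-(y-2)^2$ if $\alpha=4$, and $-\frac73+3y-(1-\gamma_5^4)y^2$ if $\alpha=5$. The last quadratic has negative discriminant, since $\gamma_5^4<1/28$. Hence $F<0$ for $\gamma_\alpha<\gamma<1$.
\end{proof}

\subsection{Zeros of $Z$}
At $w=q$ and $w=p$ we have $v=0$, so $Q(y)=0$ and $5\delta Z=F$. At $q$, we have $\delta>0$ and case (i) of Lemma \ref{sign} holds. At $p$, we have $\delta<0$ and case (ii) holds. Thus $Z(q)>0$ and $Z(p)>0$.

At a zero of $Z$, we again have $Q(y)=0$, and now $v\dot Z=F$. There are three regions to consider.

If $w<q$, then $v<0$ and case (i) holds, so $\dot Z<0$. This is impossible at the last zero before $q$.

If $w>p$, then $v<0$ and case (ii) holds, so $\dot Z>0$. This is impossible at the first zero after $p$.

If $q<w<p$, then $v>0$ and every zero is simple. If there were one, there would be an interval $[w_1,w_2]\subset(q,p)$ on which $Z\le0$, whose endpoints are zeros with $\dot Z(w_1)<0<\dot Z(w_2)$. Lemma \ref{sign} would give $y(w_1)>y_0>y(w_2)$. At an intermediate point where $y=y_0$, equations \eqref{Q} and \eqref{barrier} would give $Z>0$, a contradiction.

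Hence $Z>0$ wherever $\gamma>\gamma_\alpha$, which proves Lemma \ref{key}. \qed

\begin{thebibliography}{GM79b}

\bibitem[Am93]{Am93} E. Y. Amiran, \emph{A dynamical approach to symplectic and spectral invariants for billiards}, Comm. Math. Phys. 154 (1993), 99--110.

\bibitem[AM77]{AM77} K. G. Andersson and R. B. Melrose, \emph{The propagation of singularities along gliding rays}, Invent. Math. 41 (1977), 197--232.

\bibitem[ADK16]{ADK16} A. Avila, J. De Simoi and V. Kaloshin, \emph{An integrable deformation of an ellipse of small eccentricity is an ellipse}, Ann. of Math. 184 (2016), 527--558.

\bibitem[BG90]{BG90} T. Branson and P. Gilkey, \emph{The asymptotics of the Laplacian on a manifold with boundary}, Comm. Partial Differential Equations 15 (1990), 245--272.

\bibitem[BK18]{BK18} L. Buhovsky and V. Kaloshin, \emph{Non-isometric domains with the same Marvizi--Melrose invariants}, arXiv:1801.00952.

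\bibitem[FKS25]{FKS25} C. Fierobe, V. Kaloshin and A. Sorrentino, \emph{A billiard table close to an ellipse is deformationally spectrally rigid among dihedrally symmetric domains}, arXiv:2511.20062.

\bibitem[GM79a]{GM79a} V. Guillemin and R. Melrose, \emph{An inverse spectral result for elliptical regions in $\R^2$}, Adv. Math. 32 (1979), 128--148.

\bibitem[GM79b]{GM79b} V. Guillemin and R. Melrose, \emph{The Poisson summation formula for manifolds with boundary}, Adv. Math. 32 (1979), 204--232.

\bibitem[He16]{He16} H. Hezari, \emph{Robin spectral rigidity of strictly convex domains with a reflectional symmetry}, arXiv:1609.01011.

\bibitem[HZ12]{HZ12} H. Hezari and S. Zelditch, \emph{$C^\infty$ spectral rigidity of the ellipse}, Anal. PDE 5 (2012), 1105--1132.

\bibitem[HZ22]{HZ22} H. Hezari and S. Zelditch, \emph{One can hear the shape of ellipses of small eccentricity}, Ann. of Math. 196 (2022), 1083--1134.

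\bibitem[KS18]{KS18} V. Kaloshin and A. Sorrentino, \emph{On the local Birkhoff conjecture for convex billiards}, Ann. of Math. 188 (2018), 315--380.

\bibitem[Ko21]{Ko21} I. Koval, \emph{Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse}, arXiv:2111.12171.

\bibitem[MM82]{MM82} S. Marvizi and R. Melrose, \emph{Spectral invariants of convex planar regions}, J. Differential Geom. 17 (1982), 475--502.

\bibitem[OA26]{OA26} OpenAI, \emph{Rigidity of smooth billiards with a continuous caustic collar}, preprint (2026), github.com/openai/math.

\bibitem[PT16]{PT16} G. Popov and P. Topalov, \emph{From K.A.M. tori to isospectral invariants and spectral rigidity of billiard tables}, arXiv:1602.03155.

\bibitem[Sc14]{Sc14} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem[Sm81]{Sm81} L. Smith, \emph{The asymptotics of the heat equation for a boundary value problem}, Invent. Math. 63 (1981), 467--493.

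\bibitem[So15]{So15} A. Sorrentino, \emph{Computing Mather's $\beta$-function for Birkhoff billiards}, Discrete Contin. Dyn. Syst. 35 (2015); arXiv:1309.1008.

\bibitem[Vig18]{Vig18} A. Vig, \emph{Robin spectral rigidity of the ellipse}, J. Geom. Anal. 31 (2021); arXiv:1812.09649.

\bibitem[Vig19]{Vig19} A. Vig, \emph{The wave trace and Birkhoff billiards}, J. Spectr. Theory 12 (2022); arXiv:1910.06441.

\bibitem[Yo83]{Yo83} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983), 495--515.

\end{thebibliography}

\end{document}
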